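\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Existence of superconducting long-range order in lattice fermions with weak summable pair hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fermions on $\Z^d$ with an attractive and absolutely summable pair-hopping interaction, $J(x)\propto(R+|x|)^{-\alpha}$.
BCS theory predicts that an arbitrarily weak attraction turns a Fermi sea into a superconductor.
To our knowledge, this has been proved only for interactions of mean-field type.
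Here we prove it for $d<\alpha<d+1$, in every dimension $d\ge1$.
For any total coupling strength, any chemical potential inside the band, and any temperature below the BCS critical temperature, there is off-diagonal long-range order as soon as $(\alpha-d)/R$ is below a positive threshold that does not depend on the volume.
The order survives a weak Hubbard interaction of either sign.
It also survives a bounded random potential of any strength, at almost every Fermi level, with the extra condition $\alpha<3/2$ if $d=1$.
The proof carries Dyson's recurrence, together with the concentration estimate of Okuyama and Ohzeki, over to a non-hierarchical quantum system.
\end{abstract}

\noindent\textbf{Keywords:} Superconductivity, off-diagonal long-range order, BCS theory, long-range interaction

\section{Introduction}\label{sec1}

According to Bardeen, Cooper, and Schrieffer (BCS)~\cite{BCS}, a Fermi sea becomes superconducting at low temperatures under any attraction between pairs, however weak.
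Yang~\cite{Yang} identified the order of this phase as off-diagonal long-range order (ODLRO): the correlation between two pair operators does not decay with their distance.
Anderson~\cite{Anderson} argued that nonmagnetic impurities do not destroy this order, and Ma and Lee~\cite{ML} extended his argument to localized electrons.

These predictions are well understood when every pair interacts with every other pair with a strength proportional to the inverse volume.
In that case BCS theory is exact~\cite{Haag,Bogolubov}.
Bru and de Siqueira Pedra~\cite{BP} developed a general theory of such mean-field models on the lattice.
Mastropietro~\cite{Mastropietro} treated an interaction that has a finite range in imaginary time and is of mean-field type in space.
Bru, de Siqueira Pedra, and Rodrigues Alves~\cite{BPA} derived the mean-field thermodynamics from summable interactions whose range tends to infinity, in the spirit of Lebowitz and Penrose~\cite{LP}.
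Such a limit says nothing about ODLRO at a fixed range.
Indeed, it holds also in one and two dimensions, where short-range models have no ODLRO at positive temperatures~\cite{Hohenberg,KT}.

For a fixed summable interaction, ODLRO is known in special models.
Essler, Korepin, and Schoutens~\cite{EKS} and Shen and Qiu~\cite{SQ} found it in ground states of models with an enlarged symmetry.
Koma~\cite{Koma} proved it at positive temperatures for nearest-neighbor pair hopping in $d\ge3$ by reflection positivity~\cite{DLS,FILS}.
His model has a $\pi$ flux and half filling, and the pairing is strong compared with the one-particle hopping.
The breaking of a continuous symmetry without reflection positivity was recently established for the quantum Heisenberg ferromagnet~\cite{OAI1}, which is a model of localized spins.
However, we know of no proof of the BCS prediction itself, for an ordinary Fermi surface and an arbitrarily weak attraction, with any summable interaction.

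In this paper we give such a proof for pair hopping proportional to $(R+|x|)^{-\alpha}$ with $d<\alpha<d+1$.
We bound the long-range order parameter from both sides by its mean-field value, with an error that is a power of $(\alpha-d)/R$.
The remainder of the Hamiltonian may contain finite-range interactions and a random potential, and it need not be reflection positive.

The method comes from the hierarchical Ising model.
Dyson~\cite{Dyson} showed that the order parameter decreases by a summable amount when the volume is doubled, because the two halves can be forced to have nearly equal magnetizations at a small cost in free energy.
Okuyama and Ohzeki~\cite{OO} observed that this remains true when the halves carry independent random fields: there are few restricted partition functions, and the logarithm of each is concentrated.
The passage from the hierarchical model to $\Z^d$ usually relies on correlation inequalities, which are not available for fermions.
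We therefore run the recurrence directly on $\Z^d$, letting each box interact with its mirror images.
The coupling between two halves is then a positive quadratic form in the difference of their pair fields, as in Dyson's model.
The positivity needed here is the known reflection positivity of the function $J$ alone~\cite{FILS,BCC}; Giuliani, Lebowitz, and Lieb~\cite{GLL} used mirror images in a related way for classical variational problems.
The survival of a mean-field transition under an algebraically decaying attraction was shown in Ref.~\cite{OAI2}, by a different iteration, for a specially constructed classical fluid.

Our result does not cover pair hopping of finite range or the attractive Hubbard model itself.
The slowly decaying tail is essential to the proof.

Section~\ref{sec2} introduces the model and states the results.
Section~\ref{sec3} contains the proofs, and Section~\ref{sec4} describes what remains open.

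\section{Model and result}\label{sec2}

Let $c_{x\sigma}$, $\sigma\in\{\uparrow,\downarrow\}$, be fermion annihilation operators, and put $n_{x\sigma}=c_{x\sigma}^\dagger c_{x\sigma}$ and $n_x=n_{x\uparrow}+n_{x\downarrow}$.
An operator is even if it is a linear combination of products of an even number of fermion operators.
We fix two even operators $\Phi_0$ and $P_0$, supported in $[-r,r]^d$, with the following properties.
\begin{itemize}
\item $\Phi_0$ is self-adjoint and conserves the particle number.
\item $P_0$ lowers the particle number by two, and $\|P_0\|\le1$.
\item Both are invariant under the reflection $x_i\mapsto-x_i$ of the site labels, for each $i$.
\end{itemize}
Their translates $\Phi_x$ and $P_x$ are the local energy and the pair operator at $x$.
On the torus $(\Z/2^N\Z)^d$ we set
\begin{equation}
K_N=\sum_x\Phi_x+h\sum_xh_xn_x,\qquad S_N=\sum_xP_x ,
\end{equation}
where $h\ge0$ and the $h_x$ are independent and identically distributed in $[-1,1]$.

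Let $|x|=|x_1|+\dots+|x_d|$ be the graph distance.
For $g>0$, $R\ge1$, and $\alpha=d+s>d$, the pair hopping is
\begin{equation}
J(x)=g\,\frac{(R+|x|)^{-\alpha}}{\sum_{y\in\Z^d}(R+|y|)^{-\alpha}},\qquad\text{so that}\quad\sum_{x\in\Z^d}J(x)=g. \label{def-J}
\end{equation}
It does not depend on the volume.
The Hamiltonian with periodic boundary conditions is
\begin{equation}
H_N=K_N-\sum_{x,y}\ \sum_{z\in\Z^d}J(x-y+2^Nz)\,P_x^\dagger P_y .
\end{equation}
Write $\langle\,\cdot\,\rangle_N$ for its Gibbs state on the Fock space at inverse temperature $\beta$, and $\E$ for the average over the $h_x$.
We define
\begin{equation}
f_N=\frac{1}{2^{2dN}}\,\E\big[\langle S_N^\dagger S_N\rangle_N\big],\qquad m^2=\liminf_{N\to\infty}f_N .
\end{equation}
The system has ODLRO if $m^2>0$.

The corresponding mean-field theory is defined by
\begin{align}
p_0(z)&=\lim_{N\to\infty}\frac{1}{\beta2^{dN}}\E\log\Tr e^{-\beta(K_N-\bar zS_N-zS_N^\dagger)},\qquad z\in\mathbb C,\\
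\psi(g)&=\max_{\Delta\ge0}\Big(p_0(\Delta)-\frac{\Delta^2}{g}\Big). \label{def-psi}
\end{align}
The limit exists; see Eq.~\eqref{p0-box}.
The function $p_0$ is $2$-Lipschitz, and by conservation of the particle number it depends only on $|z|$.
The BCS gap $\Delta(g)$ is the largest maximizer in Eq.~\eqref{def-psi}.
It depends on $\beta$ and lies in $[0,2g]$.

Our main result compares $f_N$ with the mean-field value $\Delta(g)^2/g^2$.

\begin{theorem}\label{theorem1}
Let $d\ge1$, $\beta_0>0$, and $0<s_1<1$.
If $d=1$ and $h>0$, assume also that $s_1<1/2$.
There are constants $C,\delta>0$, depending only on $d,r,s_1,g,h,\beta_0$ and an upper bound on $\|\Phi_0\|$, with the following property.
For $0<s\le s_1$ and $R\ge1$, put
\[
\eps=\frac{s}{R},\qquad g_\pm=g\Big(1\pm\frac{\eps^\delta}{2}\Big).
\]
Then, for every $\beta\ge\beta_0$ and every $N$ with $2^N\ge\max(4R\eps^{-1/2},2r+1)$,
\begin{equation}
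\frac{\Delta(g_-)^2}{g^2}-C\eps^\delta\ \le\ f_N\ \le\ \frac{\Delta(g_+)^2}{g^2}+C\eps^\delta . \label{main}
\end{equation}
\end{theorem}

The parameter $\eps$ is small if $\alpha$ is fixed and $R$ is large.
It is also small if $R=1$ and $\alpha$ is close to $d$.

The basic example is the Hubbard model with on-site pairs,
\begin{equation}
K_N=-\sum_{|x-y|=1}\sum_\sigma c_{x\sigma}^\dagger c_{y\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow}+\sum_x(hh_x-\mu)n_x,\qquad P_x=c_{x\downarrow}c_{x\uparrow}. \label{Hubbard}
\end{equation}
Let $\mathcal N$ be the density-of-states measure of the one-particle matrix $T_{xy}=-\mathbf 1_{|x-y|=1}+hh_x\mathbf 1_{x=y}$.
The Cooper instability is the divergence
\begin{equation}
\int\frac{\mathcal N(dE)}{|E-\mu|}=\infty . \label{Cooper}
\end{equation}
It holds whenever $\liminf_{u\downarrow0}\mathcal N([\mu-u,\mu+u])/u>0$.
For $h=0$, this is true for every $\mu$ in the open band $(-2d,2d)$.
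For arbitrary $h$, it is true for $\mathcal N$-almost every $\mu$ by the differentiation theorem for measures.
Under Eq.~\eqref{Cooper}, for each $g>0$ there is a unique $\beta_{\rm BCS}<\infty$ with
\begin{equation}
g\int\frac{\tanh(\beta_{\rm BCS}(E-\mu)/2)}{2(E-\mu)}\,\mathcal N(dE)=1 .
\end{equation}

\begin{corollary}\label{corollary2}
Consider the model \eqref{Hubbard}, assume Eq.~\eqref{Cooper}, and let $0<s\le s_1$ with $s_1$ as in Theorem~\ref{theorem1}.
For every $g>0$ and every $\beta_0>\beta_{\rm BCS}$, there are $\eps_0,U_0,c>0$ such that
\[
m^2\ge c\qquad\text{whenever}\quad s/R\le\eps_0,\quad|U|\le U_0,\quad\beta_0\le\beta\le\infty .
\]
Here $\beta=\infty$ means that $\beta\to\infty$ before $N\to\infty$.
Moreover, for $U=0$ and any fixed $\beta<\infty$, $m^2$ converges to $\Delta(g)^2/g^2$ as $s/R\to0$.
\end{corollary}

\begin{remark}
The proof uses $J$ only through Eqs.~\eqref{mixture} and \eqref{pi-bounds} below.
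It therefore applies, with $\eps=1/R$, when only a fixed fraction of the total coupling $g$ has the form \eqref{def-J} and the rest is proportional to $e^{-|x|/R}$.
The fraction may be arbitrarily small, and the constants depend on it.
\end{remark}

\section{Proof of Theorem \ref{theorem1}}\label{sec3}

We compare a box with its two halves, and iterate until the box is small enough for mean-field theory to apply.

Throughout, $C$ and $c$ are positive constants with the dependence stated in Theorem~\ref{theorem1}.
In particular, they do not depend on $s$, $R$, or $\beta$.
The symbol $O(t)$ denotes a number or an operator of norm at most $Ct$.
Fix $\nu\in(s_1,1)$, with $\nu<d/2$ if $h>0$, and put
\begin{equation}
a=\frac{\nu-s_1}{2},\qquad\eta=\frac{a(1-s_1)}{2},\qquad\delta=\frac\eta2 .
\end{equation}
These exponents satisfy
\begin{equation}
s+2\eta\le s+a(1-s),\qquad s+2\eta\le(1-a)\nu<\nu<1 . \label{exponents}
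\end{equation}

For a self-adjoint operator $H$ on the Fock space of a finite set $\Lambda$, let
\[
p(H)=\frac{1}{\beta|\Lambda|}\E\log\Tr e^{-\beta H}.
\]
We use the following elementary facts without further comment.
\begin{itemize}
\item If $H\le H'+t|\Lambda|$, then $p(H)\ge p(H')-t$.
\item Even operators with disjoint supports commute, and the trace of their product factorizes.
\item If a matrix $M$ is positive semidefinite, then $\sum_{x,y}M(x,y)Q_x^\dagger Q_y\ge0$ for any operators $Q_x$.
\item A symmetric matrix with nonnegative entries and row sums at most $g$ has norm at most $g$.
\end{itemize}

We first write $J$ as a mixture of the probability kernels $k_\lambda(x)=\tanh^d(\lambda/2)\,e^{-\lambda|x|}$.
The identity $\Gamma(\alpha)(R+|x|)^{-\alpha}=\int_0^\infty\lambda^{\alpha-1}e^{-\lambda(R+|x|)}d\lambda$ gives
\begin{equation}
J=g\int_0^\infty k_\lambda\,\pi(d\lambda), \label{mixture}
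\end{equation}
where $\pi$ is the probability measure proportional to $w(\lambda)\lambda^{s-1}e^{-R\lambda}d\lambda$, and $w(\lambda)=(\frac\lambda2\coth\frac\lambda2)^d$.
We have $1\le w(\lambda)\le(1+\lambda)^d$.
The gamma distribution $R^s\lambda^{s-1}e^{-R\lambda}d\lambda/\Gamma(s)$ has $j$-th moment at most $j!\,s/R$ for $j\ge1$, so the mean of $w$ under it lies in $[1,C]$.
Since $w(\lambda)e^{-R\lambda}\le C$ and $1/2\le s\Gamma(s)\le1$, we obtain
\begin{equation}
\pi([0,u])\le C(Ru)^s\ \ (u>0),\qquad
\pi([0,u])\ge c(Ru)^s\ \ (0<Ru\le1),\qquad
\int\lambda\,\pi(d\lambda)\le C\eps . \label{pi-bounds}
\end{equation}

A \emph{box} $\Lambda\subset\Z^d$ is a product of intervals whose lengths are powers of two.
Each of its directions is labeled either periodic or reflecting.
To an interval $\{n+1,\dots,n+L\}$ we attach a group of isometries of $\Z$.
In a periodic direction it is generated by the translation by $L$.
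In a reflecting direction it is generated by the reflections in $n+\frac12$ and $n+L+\frac12$.
Let $G_\Lambda$ be the product of these groups.
The images $\gamma\Lambda$, $\gamma\in G_\Lambda$, tile $\Z^d$.
For $x,y\in\Lambda$ we define
\begin{equation}
k_\lambda^\Lambda(x,y)=\sum_{\gamma\in G_\Lambda}k_\lambda(x-\gamma y),\qquad J^\Lambda=g\int k_\lambda^\Lambda\,\pi(d\lambda).
\end{equation}

The matrix $k_\lambda^\Lambda$ is symmetric, has row sums $1$, and is the tensor product of its one-dimensional versions.
It is also positive semidefinite.
To see this, extend a vector on $\Lambda$ to a $G_\Lambda$-invariant function on $\Z^d$, and restrict it to a large cube.
The quadratic form of $k_\lambda$ on this restriction is nonnegative, because $k_\lambda$ has a positive Fourier transform.
After division by the number of tiles, it converges to the quadratic form of $k_\lambda^\Lambda$.

Every $\gamma$ is an isometry, so
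\begin{equation}
k_\lambda^\Lambda(x',y')\le e^{\lambda(|x-x'|+|y-y'|)}\,k_\lambda^\Lambda(x,y). \label{ratio}
\end{equation}
We need two consequences of this bound.
First, divide $\Lambda$ into cubic \emph{cells} whose side $\ell$ is a power of two.
For a matrix $M$, let $\overline M(x,y)$ be its average over the pair of cells containing $x$ and $y$.
For any two cells $B$ and $B'$,
\begin{equation}
\sum_{x\in B,\,y\in B'}\big|k_\lambda^\Lambda(x,y)-\overline{k_\lambda^\Lambda}(x,y)\big|
\le C\min(1,\lambda\ell)\sum_{x\in B,\,y\in B'}k_\lambda^\Lambda(x,y), \label{cell}
\end{equation}
since the ratio of the two sums is at most $\min(2,e^{2d\lambda\ell}-1)$.

Second, suppose that all sides of $\Lambda$ are at most $2L$, where $L\ge R$.
Put
\[
\rho=\frac RL,\qquad u=\frac{\rho^\eta}{L},\qquad
J_{\rm low}^\Lambda=g\int_{[0,u]}k_\lambda^\Lambda\,\pi(d\lambda),\qquad g_{\rm low}=g\,\pi([0,u]).
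\]
By Eq.~\eqref{ratio}, any two entries of $J_{\rm low}^\Lambda$ have ratio at most $e^{4d\rho^\eta}$.
Its row sums are $g_{\rm low}$, and hence
\begin{equation}
e^{-4d\rho^\eta}\,\frac{g_{\rm low}}{|\Lambda|}\le J_{\rm low}^\Lambda(x,y)\le e^{4d\rho^\eta}\,\frac{g_{\rm low}}{|\Lambda|}. \label{flat}
\end{equation}
Equation~\eqref{pi-bounds} gives $g_{\rm low}\ge c\rho^{s(1+\eta)}\ge c\rho^{s+\eta}$.
We can therefore fix a constant $c_1\in(0,g/2]$ such that
\begin{equation}
\kappa(L):=c_1(R/L)^{s+\eta}\le e^{-4d}g_{\rm low}\qquad\text{for all }L\ge R. \label{def-kappa}
\end{equation}

Next we define the Hamiltonian of a box.
Let $\Lambda^\circ=\{x:x+[-r,r]^d\cap\Z^d\subset\Lambda\}$.
Put $P_x^\Lambda=P_x$ for $x\in\Lambda^\circ$, and $P_x^\Lambda=0$ otherwise.
We set
\begin{gather}
K_\Lambda=\sum_{x\in\Lambda^\circ}\Phi_x+h\sum_{x\in\Lambda}h_xn_x,\qquad S_\Lambda=\sum_{x\in\Lambda}P_x^\Lambda,\\
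H_\Lambda=K_\Lambda-\sum_{x,y\in\Lambda}J^\Lambda(x,y)(P_x^\Lambda)^\dagger P_y^\Lambda,\qquad
p_\Lambda(\kappa)=p\Big(H_\Lambda+\frac{\kappa}{|\Lambda|}S_\Lambda^\dagger S_\Lambda\Big).
\end{gather}
Suppose that $\Lambda$ is cut into boxes with sides at least $L$, and that $\Phi_x$ and $P_x$ are truncated according to the smaller boxes.
This affects only $O(|\Lambda|/L)$ sites.
It thus changes $K_\Lambda$, $S_\Lambda$, and every form $\sum M(x,y)P_x^\dagger P_y$ with $M$ symmetric and $\sum_y|M(x,y)|\le C$ by $O(|\Lambda|/L)$.
We call this the \emph{cutting error}.
For example, cutting a large torus into translates of a box $\Lambda$ with shortest side $L$ shows that $p_0$ exists, and that
\begin{equation}
\big|p(K_\Lambda-\bar zS_\Lambda-zS_\Lambda^\dagger)-p_0(z)\big|\le C(1+|z|)/L . \label{p0-box}
\end{equation}

For a box with shortest side $L\ge R$, the quantity that we iterate is
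\begin{equation}
F_\Lambda=\frac{p_\Lambda(0)-p_\Lambda(\kappa(L))}{\kappa(L)} .
\end{equation}
Since $p_\Lambda$ is convex, $F_\Lambda$ is a lower bound on the average of $S_\Lambda^\dagger S_\Lambda/|\Lambda|^2$ in the Gibbs state of $H_\Lambda$.

Finally, we introduce the restricted partition functions.
Divide a box $A$ into cells of side $\ell$.
For each cell $B$, write $\ell^{-d}\sum_{x\in B}P_x^A=X+iY$ with $X$ and $Y$ self-adjoint.
List all these operators as $X_1,\dots,X_n$, where $n=2|A|/\ell^d$.
They have norm at most $1$.
As they do not commute, we restrict them by a quadratic penalty.
For $0<v\le4g$ and $b\in\mathcal B=(\ell^{-d}\Z\cap[-1,1])^n$, let
\begin{equation}
H[b]=H+v\ell^d\sum_{j=1}^n(X_j-b_j)^2,\qquad Z_b=\Tr e^{-\beta H[b]} .
\end{equation}
The cost of the best restriction that does not depend on the random potential is
\begin{equation}
\mathcal E(H,v)=p(H)-\max_{b\in\mathcal B}p(H[b]).
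\end{equation}

\begin{lemma}\label{lemma-rec}
Let $L\ge R$ and $\rho=R/L$, and let all sides of $\Lambda$ be $L$ or $2L$.
Let $A$ be obtained from $\Lambda$ by halving a side of length $2L$ and labeling that direction reflecting.
Then, for every cell size $\ell\le L$,
\begin{equation}
F_\Lambda\ge F_A-C\rho^\eta-\frac{1}{\kappa(L)}\Big(\frac CL+\frac{CR^s\ell^{1-s}}{L}+\mathcal E(H_A,4g)\Big). \label{rec}
\end{equation}
\end{lemma}

\begin{remark}
This is the counterpart of the recurrence inequalities in Refs.~\cite{Dyson,OO}.
On the hierarchical lattice the coupling between the halves is constant, so one cell suffices and the two terms proportional to $1/L$ are absent.
These terms are the source of the condition $s<1$.
\end{remark}

\begin{proof}[\textbf{Proof of Lemma \ref{lemma-rec}}]
We may assume that the first direction is halved.
Shift that coordinate so that it runs over the half-integers in $(-L,L)$.
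Let $\theta$ be the reflection $x_1\mapsto-x_1$, and let $A=\{x\in\Lambda:x_1>0\}$ and $A'=\theta A$.

In the first direction, $G_A$ consists of the maps $t\mapsto\pm t+2Lj$ with $j\in\Z$.
The group $G_\Lambda$ consists of the maps $t\mapsto t+2Lj$ in the periodic case, and of $t\mapsto t+4Lj$ and $t\mapsto2L-t+4Lj$ in the reflecting case.
In both cases $G_A$ is the disjoint union of $G_\Lambda$ and $G_\Lambda\theta$, and $J^\Lambda(\theta x,\theta y)=J^\Lambda(x,y)$.
For $x,y\in A$, put $D(x,y)=J^\Lambda(x,\theta y)$.
This matrix is symmetric, and
\[
J^A(x,y)=J^{A'}(\theta x,\theta y)=J^\Lambda(x,y)+D(x,y).
\]
Including the cutting error, we obtain
\begin{equation}
H_\Lambda=H_A+H_{A'}+W+O(|\Lambda|/L),\qquad
W=\sum_{x,y\in A}D(x,y)Q_x^\dagger Q_y,\qquad Q_x=P_x^A-P_{\theta x}^{A'} . \label{split}
\end{equation}

Each matrix $D_\lambda(x,y)=k_\lambda^\Lambda(x,\theta y)$ is positive semidefinite.
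Indeed, it is a tensor product, and its factors in the directions $2,\dots,d$ are positive semidefinite as shown above.
Summing the geometric series, we find that the first factor is $\tanh(\lambda/2)$ times
\[
\frac{e^{-\lambda x_1}e^{-\lambda y_1}+e^{-\lambda(L-x_1)}e^{-\lambda(L-y_1)}}{1-e^{-2\lambda L}}
\qquad\text{or}\qquad
\frac{2\cosh\lambda(L-x_1)\,\cosh\lambda(L-y_1)}{\sinh2\lambda L}
\]
in the periodic and the reflecting case, respectively.
Both are positive semidefinite.

We first bound $W$ from below.
Write $\kappa=\kappa(L)$.
Since $\kappa\le g_{\rm low}$, the positivity of the $D_\lambda$ and Eq.~\eqref{flat} give
\[
W\ge\frac{\kappa}{g_{\rm low}}\sum_{x,y\in A}J_{\rm low}^\Lambda(x,\theta y)Q_x^\dagger Q_y
\ge\frac{\kappa}{|\Lambda|}(S_A-S_{A'})^\dagger(S_A-S_{A'})-C\kappa\rho^\eta|\Lambda| .
\]
We have $S_\Lambda=S_A+S_{A'}+O(|\Lambda|/L)$ and $|\Lambda|=2|A|$.
The parallelogram identity therefore yields
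\[
H_\Lambda+\frac{\kappa}{|\Lambda|}S_\Lambda^\dagger S_\Lambda
\ge\Big(H_A+\frac{\kappa}{|A|}S_A^\dagger S_A\Big)+\Big(H_{A'}+\frac{\kappa}{|A|}S_{A'}^\dagger S_{A'}\Big)-C\Big(\kappa\rho^\eta+\frac1L\Big)|\Lambda| .
\]
The map $c_{x\sigma}\mapsto c_{\theta x,\sigma}$ preserves the trace.
It carries the first bracket to the second, with the random potential reflected.
The two brackets thus have the same value of $p$, and
\begin{equation}
p_\Lambda(\kappa)\le p_A(\kappa)+C\kappa\rho^\eta+C/L . \label{upper}
\end{equation}

We next bound $W$ from above.
The points $\gamma\theta y$, with $\gamma\in G_\Lambda$ and $y\in A$, are distinct and lie outside $A$.
For a given $z$, at most $|A||z|/L$ sites $x\in A$ have $x-z\notin A$.
Hence
\[
\sum_{x,y\in A}D_\lambda(x,y)\le\frac{|A|}{L}\sum_z|z|k_\lambda(z)=\frac{d\,|A|}{L\sinh\lambda}\le\frac{d\,|A|}{L\lambda}.
\]
Together with Eqs.~\eqref{cell} and \eqref{pi-bounds}, this gives
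\begin{equation}
\begin{split}
\sum_{x,y\in A}|D(x,y)-\overline D(x,y)|
&\le\frac{C|A|}{L}\int\min(\ell,1/\lambda)\,\pi(d\lambda)\\
&\le\frac{C|A|}{L}\int_0^\ell\pi([0,1/t])\,dt
\le C|A|\frac{R^s\ell^{1-s}}{L}.
\end{split}\label{coarse}
\end{equation}

Let $q_B$ be the average of $Q_x$ over the cell $B$, and let $X_j'$ be the mirror image of $X_j$ in $A'$.
The matrix $\overline D$ is constant on pairs of cells and has norm at most $g$.
For self-adjoint $X$ and $Y$, we have $(X+iY)^\dagger(X+iY)\le2(X^2+Y^2)$ and $(X-Y)^2\le2(X^2+Y^2)$.
It follows that, for every $b\in\mathcal B$,
\[
\begin{split}
\sum_{x,y\in A}\overline D(x,y)Q_x^\dagger Q_y
&\le g\ell^d\sum_Bq_B^\dagger q_B
\le2g\ell^d\sum_j(X_j-X_j')^2\\
&\le4g\ell^d\sum_j\big((X_j-b_j)^2+(X_j'-b_j)^2\big).
\end{split}
\]
By Eqs.~\eqref{split} and \eqref{coarse}, with $v=4g$,
\[
H_\Lambda\le H_A[b]+H_{A'}[b]+C\,\frac{1+R^s\ell^{1-s}}{L}\,|\Lambda| .
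\]
For a nonrandom $b$, the two restricted partition functions have the same distribution.
Taking the best such $b$, we find
\begin{equation}
p_\Lambda(0)\ge p_A(0)-\mathcal E(H_A,4g)-C\,\frac{1+R^s\ell^{1-s}}{L}. \label{lower}
\end{equation}

The shortest side of $\Lambda$ is at least $L$, so $F_\Lambda$ is a difference quotient with step at most $\kappa$.
By convexity, $F_\Lambda\ge(p_\Lambda(0)-p_\Lambda(\kappa))/\kappa$.
Inserting Eqs.~\eqref{upper} and \eqref{lower} proves Eq.~\eqref{rec}.
\end{proof}

It remains to estimate $\mathcal E$.
We call an operator \emph{local} if it is a sum of even terms, each supported on at most $C$ sites, and the norms of the terms containing any given site add up to at most $C$.
The sites of a term may be far apart.
In particular, $H_A$ is local.

\begin{lemma}\label{lemma-conc}
Let $H$ be the sum of $h\sum_{x\in A}h_xn_x$ and a nonrandom, self-adjoint, local operator in the box $A$.
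For $0<v\le4g$,
\begin{equation}
\mathcal E(H,v)\le C\,\frac{\log2\ell}{\ell^d}+Ch\Big(\frac{\log2\ell}{\ell^d}\Big)^{1/2}\le C\ell^{-\nu}.
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemma-conc}}]
We begin with a quantum substitute for the pigeonhole principle.
Its proof uses Jensen's inequality in the same way as the Berezin--Lieb inequality~\cite{Lieb}.
Let $G$ and $X$ be self-adjoint matrices with $\|X\|\le1$, let $V,\tau>0$, and put $G_t=G+V(X-t)^2$.
We claim that
\begin{equation}
\Tr e^{-\beta G}\le\Big(1+\frac1\tau\Big)e^{\beta e_0}\max_{|t|\le1}\Tr e^{-\beta G_t},\qquad
e_0=V\tau^2+\frac{\|[X,[X,G]]\|}{8\tau^2}. \label{pigeon}
\end{equation}

Let $\chi_t=(2\pi\tau^2)^{-1/4}e^{-(X-t)^2/4\tau^2}$.
A Gaussian integration in an eigenbasis of $X$ shows that
\[
\int\chi_t^2\,dt=1,\qquad\int\chi_t(X-t)^2\chi_t\,dt=\tau^2,\qquad
\int\chi_tG\chi_t\,dt=\E_\xi\big[e^{i\xi X}Ge^{-i\xi X}\big],
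\]
where $\xi$ is a centered Gaussian variable of variance $1/(4\tau^2)$.
Taylor's formula gives
\[
\|e^{i\xi X}Ge^{-i\xi X}-G-i\xi[X,G]\|\le\frac{\xi^2}{2}\|[X,[X,G]]\| .
\]
Thus $\int\chi_tG_t\chi_t\,dt\le G+e_0$.

Let $\phi$ be a normalized eigenvector of $G$ with eigenvalue $E$.
The spectral measures of $G_t$ in the vectors $\chi_t\phi$, integrated over $t$, form a probability measure with mean at most $E+e_0$.
By Jensen's inequality,
\[
e^{-\beta(E+e_0)}\le\int\langle\chi_t\phi,e^{-\beta G_t}\chi_t\phi\rangle\,dt .
\]
Summing over an eigenbasis, we obtain
\[
e^{-\beta e_0}\Tr e^{-\beta G}\le\int\|\chi_t\|^2\Tr e^{-\beta G_t}\,dt .
\]
Since $\|X\|\le1$, we have $\int\|\chi_t\|^2dt\le1+2/\sqrt{2\pi\tau^2}\le1+1/\tau$.
Also, $G_t\ge G_1$ for $t>1$, and $G_t\ge G_{-1}$ for $t<-1$.
This proves Eq.~\eqref{pigeon}.

Fix the random potential.
We apply Eq.~\eqref{pigeon} to $X_1,\dots,X_n$ in turn, with $V=v\ell^d$ and $\tau^2=\ell^{-d}$.
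At each step, $G$ is $H$ plus the penalties already chosen.
Each $X_j$ has the form $\ell^{-d}\sum_{x\in B}O_x$, where $O_x$ is even, has norm at most $1$, and is supported within $x+[-r,r]^d$.
A penalty therefore equals $v\ell^{-d}\sum_{x,y\in B}(O_x-t)(O_y-t)$ with $|t|\le1$.
Consequently $G$ is local at every step, with constants independent of the step.

Consider a term $G_T$ of $G$ with support $T$.
The commutator $[O_x,[O_y,G_T]]$ vanishes unless the support of $O_y$ meets $T$.
For given $y$ and $T$, it is nonzero for at most $C$ sites $x$.
Hence
\[
\|[X_j,[X_j,G]]\|\le\ell^{-2d}\cdot C\ell^d,\qquad\text{and so}\quad e_0\le C .
\]
Rounding $t$ to the nearest point of $\ell^{-d}\Z$ changes $G_t$ by at most $4v$ in norm.
After $n$ steps we have
\begin{equation}
\log\Tr e^{-\beta H}\le\max_{b\in\mathcal B}\log Z_b+Cn(\beta+\log2\ell). \label{sample}
\end{equation}

The maximizer in Eq.~\eqref{sample} depends on the random potential.
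We remove this dependence by concentration, as in Ref.~\cite{OO}.
Changing one $h_x$ changes $\log Z_b$ by at most $4\beta h$.
The bounded differences inequality~\cite{BLM} states that a function $\zeta$ of $k$ independent variables, which changes by at most $\omega$ when one variable is changed, satisfies $\E e^{t(\zeta-\E\zeta)}\le e^{kt^2\omega^2/8}$.
Thus $\zeta_b=\log Z_b-\E\log Z_b$ satisfies, for every $t>0$,
\[
\E\max_b\zeta_b\le\frac1t\log\sum_b\E e^{t\zeta_b}\le\frac{\log|\mathcal B|}{t}+2t\beta^2h^2|A| .
\]
Optimizing over $t$, we get
\begin{equation}
\E\max_b\log Z_b\le\max_b\E\log Z_b+2\beta h\sqrt{2|A|\log|\mathcal B|}. \label{emax}
\end{equation}
Here $\log|\mathcal B|=n\log(2\ell^d+1)$ and $n=2|A|/\ell^d$.
We take the expectation of Eq.~\eqref{sample}, insert Eq.~\eqref{emax}, and divide by $\beta|A|$.
As $\beta\ge\beta_0$, this gives the first inequality of the lemma.
The second follows from the choice of $\nu$.
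\end{proof}

The recurrence needs an initial value.
We obtain it from a quantitative form of the Lebowitz--Penrose argument~\cite{LP,BPA}, in which Lemma~\ref{lemma-conc} takes the place of Bogolubov's approximating Hamiltonian estimate~\cite{Bogolubov}.

\begin{lemma}\label{lemma-mf}
Let $\Lambda$ be a box with shortest side $L$, and let $\ell\le L$ be a cell size.
Suppose that $|\kappa|\le g/2$ and that $J^\Lambda(x,y)\ge\kappa/|\Lambda|$ for all $x,y\in\Lambda$.
Then
\begin{equation}
p_\Lambda(0)\ge\psi(g)-C/L,\qquad p_\Lambda(\kappa)\le\psi(g-\kappa)+C(\eps\ell+\ell^{-\nu}).
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lemma-mf}}]
Put $\Delta=\Delta(g)$.
The matrix $J^\Lambda$ is positive semidefinite with row sums $g$.
Expanding
\[
\sum_{x,y}J^\Lambda(x,y)(P_x^\Lambda-\Delta/g)^\dagger(P_y^\Lambda-\Delta/g)\ge0
\]
gives $H_\Lambda\le K_\Lambda-\Delta(S_\Lambda+S_\Lambda^\dagger)+|\Lambda|\Delta^2/g$.
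The first bound now follows from Eq.~\eqref{p0-box}.

For the second bound, let $M(x,y)=J^\Lambda(x,y)-\kappa/|\Lambda|$ and $g'=g-\kappa$.
The matrix $M$ is symmetric, with nonnegative entries and row sums $g'$.
The same is true of $\overline M$, which therefore has norm at most $g'$.
By Eqs.~\eqref{cell} and \eqref{pi-bounds}, $\sum_{x,y}|M(x,y)-\overline M(x,y)|\le C\eps\ell|\Lambda|$.
We replace $M$ by $\overline M$ and cut $\Lambda$ into its cells, obtaining
\begin{equation}
H_\Lambda+\frac{\kappa}{|\Lambda|}S_\Lambda^\dagger S_\Lambda\ge\sum_B\big(K_B-g'\ell^{-d}S_B^\dagger S_B\big)-C\Big(\eps\ell+\frac1\ell\Big)|\Lambda| . \label{cells}
\end{equation}

In one cell, write $S_B=\ell^d(X+iY)$.
Since $\|[X,Y]\|\le C\ell^{-d}$, the bracket in the sum equals $H+O(1)$, where $H=K_B-g'\ell^d(X^2+Y^2)$ is local.
We apply Lemma~\ref{lemma-conc} to $H$, with $A=B$ and $v=g'$.
The quadratic terms cancel, and
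\[
H[b]=K_B-\bar zS_B-zS_B^\dagger+\ell^d|z|^2/g',\qquad z=g'(b_1+ib_2).
\]
By Eq.~\eqref{p0-box}, $p(H[b])\le\psi(g')+C/\ell$ for all $b$.
Hence $p(H)\le\psi(g')+C\ell^{-\nu}$, and Eq.~\eqref{cells} gives the second bound.
\end{proof}

We now combine the three lemmas.

\begin{proof}[\textbf{Proof of Theorem \ref{theorem1}}]
For $0<g_1<g_2$, using each maximizer in Eq.~\eqref{def-psi} as a trial value for the other coupling gives
\begin{equation}
\frac{\Delta(g_1)^2}{g_1g_2}\le\frac{\psi(g_2)-\psi(g_1)}{g_2-g_1}\le\frac{\Delta(g_2)^2}{g_1g_2}. \label{slope}
\end{equation}
In particular, $\Delta$ is nondecreasing in the coupling.

Choose powers of two $L_0$ and $\ell_0$ with
\[
R\eps^{-1/2}\le L_0<2R\eps^{-1/2},\qquad\tfrac12\eps^{-1/2}<\ell_0\le\eps^{-1/2}.
\]
Then $1\le\ell_0\le L_0$, $R\le L_0$, and
\begin{equation}
L_0^{-1}+\eps\ell_0+\ell_0^{-\nu}\le C\eps^{\nu/2},\qquad
c\,\eps^{(s+\eta)/2}\le\kappa(L_0)\le\tfrac g2\,\eps^\delta . \label{scales}
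\end{equation}
Let $\Lambda_0$ be a cube of side $L_0$ with all directions reflecting.
By Eqs.~\eqref{flat} and \eqref{def-kappa}, Lemma~\ref{lemma-mf} applies to $\Lambda_0$ with $\kappa=\kappa(L_0)$ and $\ell=\ell_0$.
Using Eqs.~\eqref{slope} and \eqref{scales} and the inequality $\nu-s-\eta\ge\eta$, we find
\begin{equation}
F_{\Lambda_0}\ge\frac{\psi(g)-\psi(g-\kappa(L_0))-C\eps^{\nu/2}}{\kappa(L_0)}\ge\frac{\Delta(g_-)^2}{g^2}-C\eps^\delta . \label{initial}
\end{equation}

In Lemma~\ref{lemma-rec}, take $\ell$ to be the power of two with $L\rho^a/2<\ell\le L\rho^a$.
This is an allowed cell size, because $1\le\rho^{a-1}\le L\rho^a\le L$.
By Lemma~\ref{lemma-conc} and Eq.~\eqref{exponents}, the bracket in Eq.~\eqref{rec} is at most
\[
C\big(\rho+\rho^{s+a(1-s)}+\rho^{(1-a)\nu}\big)\le C\rho^{s+2\eta}.
\]
As $\kappa(L)=c_1\rho^{s+\eta}$, the recurrence becomes
\begin{equation}
F_\Lambda\ge F_A-C(R/L)^\eta . \label{rec2}
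\end{equation}

Let $\Lambda_*$ be the cube of side $2^N\ge2L_0$ with all directions periodic.
Starting from $\Lambda_*$, halve the directions $1,2,\dots,d,1,2,\dots$ in turn until $\Lambda_0$ is reached.
Each value $L=2^jL_0<2^N$ occurs in $d$ steps.
Summing Eq.~\eqref{rec2} gives
\begin{equation}
F_{\Lambda_*}\ge F_{\Lambda_0}-Cd\sum_{j\ge0}\Big(\frac{R}{2^jL_0}\Big)^\eta\ge F_{\Lambda_0}-C\eps^\delta . \label{summed}
\end{equation}

Let $\tilde p(\kappa)=p(H_N+\kappa2^{-dN}S_N^\dagger S_N)$.
This function is convex, and $\tilde p'(0)=-f_N$.
For $|\kappa|\le g/2$, it differs from $p_{\Lambda_*}(\kappa)$ by the cutting error $O(2^{-N})$.
Therefore
\[
f_N\ge\frac{\tilde p(0)-\tilde p(\kappa(2^N))}{\kappa(2^N)}\ge F_{\Lambda_*}-C(R/2^N)^{1-s-\eta}\ge F_{\Lambda_*}-C\eps^\delta .
\]
With Eqs.~\eqref{initial} and \eqref{summed}, this is the lower bound in Eq.~\eqref{main}.

For the upper bound, apply Lemma~\ref{lemma-mf} to $\Lambda_*$ with $\kappa=-g\eps^\delta/2$ and $\ell=\ell_0$.
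Its hypothesis holds because $\kappa<0$.
Convexity, Eq.~\eqref{slope}, and $\nu/2\ge2\delta$ give
\[
f_N\le\frac{\tilde p(\kappa)-\tilde p(0)}{|\kappa|}\le\frac{\psi(g_+)-\psi(g)+C\eps^{\nu/2}}{g_+-g}\le\frac{\Delta(g_+)^2}{g^2}+C\eps^\delta .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corollary2}}]
The model \eqref{Hubbard} satisfies our assumptions if each hopping term is shared equally between its two endpoints.

First let $U=0$.
The one-particle matrix is real and symmetric, so it has a real orthonormal eigenbasis.
In terms of the corresponding fermion operators $a_{j\sigma}$, we have $S_N=\sum_ja_{j\downarrow}a_{j\uparrow}$.
The trace defining $p_0(\Delta)$ thus factorizes.
An eigenvalue $E$ contributes the factor $4e^{-\beta(E-\mu)}\cosh^2\big(\frac\beta2\sqrt{(E-\mu)^2+\Delta^2}\big)$.
It follows that
\begin{gather}
p_0(\Delta)-p_0(0)-\frac{\Delta^2}{g}=\int_0^{\Delta^2}\Big(I_\beta(y)-\frac1g\Big)dy, \label{gain}\\
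I_\beta(y)=\int\frac{\tanh\big(\frac\beta2\sqrt{(E-\mu)^2+y}\big)}{2\sqrt{(E-\mu)^2+y}}\,\mathcal N(dE).\nonumber
\end{gather}
The function $I_\beta(y)$ is strictly decreasing in $y$ and strictly increasing in $\beta$.
The maximizer $\Delta(g)$ is therefore unique, and hence continuous in $g$.
It solves the gap equation $gI_\beta(\Delta^2)=1$ if $\beta>\beta_{\rm BCS}$, and it vanishes otherwise.
The last assertion of the corollary now follows from Eq.~\eqref{main}.

For the first assertion, choose $g'<g$ with $g'I_{\beta_0}(0)>1$.
Let $e_*>0$ be the maximum over $\Delta$ of the expression \eqref{gain} at $(\beta_0,g')$.
At the coupling $g'$, the maximum is at least $e_*$ for all $\beta\ge\beta_0$.
The Hubbard term changes $p_0$ by at most $|U|$, so the maximum stays at least $e_*/2$ for $|U|\le U_0:=e_*/4$.
Since $p_0$ is $2$-Lipschitz, this forces $\Delta(g')\ge e_*/4$.
If $\eps$ is small enough, then $g_-\ge g'$, and Eq.~\eqref{main} gives
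\[
f_N\ge\frac{e_*^2}{16g^2}-C\eps^\delta\ge\frac{e_*^2}{32g^2}.
\]
This bound and the range of $N$ in which it holds are independent of $\beta\ge\beta_0$.
It therefore persists as $\beta\to\infty$ at fixed $N$.
\end{proof}

\section{Discussions}\label{sec4}

We have shown that a fixed, summable, arbitrarily weak pair hopping can make a Fermi sea superconducting, and that the BCS gap equation gives the order parameter up to an error that vanishes with $(\alpha-d)/R$.
In the random case, the disorder enters the gap equation only through the density of states.
Corollary~\ref{corollary2} is thus a version of Anderson's theorem for an interacting model that is not of mean-field type.
It holds whether or not the one-particle states are localized.

Theorem~\ref{theorem1} does not require $K_N$ to be solvable or the pairs to be on-site.
For example, it allows $d_{x^2-y^2}$ pairs on the square lattice and a Hubbard interaction of any strength.
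Whenever $\Delta(g')>0$ for some $g'<g$, it gives ODLRO for small $\eps$.

The conditions on $\alpha$ come from a comparison of three energies in a box of side $L$.
Misaligning the pair fields of the two halves costs about $L^{2d-\alpha}$.
This must exceed the cutting error $L^{d-1}$, which requires $\alpha<d+1$.
It must also exceed the fluctuation $L^{d/2}$ of the free energy, which requires $\alpha<3d/2$ when $h>0$.
For $d=1$ and $h=0$, the interval $1<\alpha<2$ is the whole range in which the Mermin--Wagner argument permits a summable power law to break a continuous symmetry at positive temperature (compare Ref.~\cite{Bruno}).
For $d=1$ and $h>0$, our threshold $3/2$ is the same as in Ref.~\cite{OO}.
We expect that it is not optimal here, since the random potential preserves the gauge symmetry, but we have not proved this.

Several questions remain open.
The threshold $\eps_0$ depends on $g$, so we do not obtain ODLRO for all $g>0$ at one fixed pair $(\alpha,R)$.
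Above the BCS critical temperature, we show that $m^2$ is small, and not that it vanishes.
Most importantly, for $\alpha\ge d+1$ and for finite-range pair hopping, the cutting error is no longer negligible.
A proof of superconductivity in those cases would need an estimate of the boundary free energy that is finer than the norm bound used here.

\end{document}
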